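\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\pidj}{\pi_1^{\mathrm{dJ}}}
\newcommand{\piet}{\pi_1^{\mathrm{\acute{e}t}}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}

\title{Asphericity of $p$-adic Analytic Spaces and the de Jong Fundamental Group}
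\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The de Jong fundamental group $\pidj$ of a non-archimedean analytic space classifies the \'etale coverings, usually of infinite degree, that are locally disjoint unions of finite ones.

We prove that in residue characteristic $p>0$ every connected paracompact analytic space without boundary is a $K(\pi,1)$ for this group: its \'etale cohomology with finite coefficients is the cohomology of $\pidj$. This includes all algebraic varieties and all proper rigid spaces, smooth or not. The proof rests on an extension theorem, which produces global coverings with a prescribed compact piece.

We also show that closed subspaces, affinoid domains and fibres induce topological embeddings on $\pidj$, that the fundamental exact sequence holds for $\pidj$, and that the K\"unneth formula does not.
\end{abstract}

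\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a connected analytic space over a non-archimedean field $K$. Following de Jong \cite{deJong}, call $Y\to X$ a \textbf{covering} if, locally on the Berkovich space of $X$, it is a disjoint union of finite \'etale maps. Examples are the uniformization of a Tate curve, the Gross--Hopkins period map from the open disc to $\PP^1$, and the space of lattices in a $\QQ_\ell$-local system. Coverings are classified by a topological group $\pidj(X)$, the \textbf{de Jong fundamental group}.

Like the pro-\'etale fundamental group of a scheme \cite{BS}, this is a Noohi group. It is much harder to understand. The pro-\'etale fundamental group of a normal variety is profinite, whereas the period map shows that $\pidj$ is already non-compact for $\PP^1$ over $\mathbb{C}_p$. We show that the size of $\pidj$ has a precise meaning: in positive residue characteristic, \emph{the fundamental group carries all the \'etale cohomology of the space}.

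\subsection*{Classical results}
Three lines of earlier work are relevant.

\begin{enumerate}
\item \emph{Exact sequences.} Grothendieck \cite{SGA1} proved the fundamental exact sequence, the homotopy exact sequence and the K\"unneth formula for $\piet$. Lara \cite{Lara} proved the first and the third for the pro-\'etale fundamental group, and proposed to look for similar results for $\pidj$. For schemes, these results have since been refined using the condensed homotopy type \cite{HHLMMW}.

\item \emph{Asphericity.} Artin showed that smooth varieties in characteristic zero are Zariski locally $K(\pi,1)$ spaces. In rigid geometry one has the following theorem, due to Scholze for $p$-torsion coefficients over $\QQ_p$ \cite[Thm.\ 4.9]{Scholze} and to Achinger in general.

\begin{theorem}[{\cite[\S 6]{Achinger}}]\label{thm:achinger}
Let $U$ be a connected affinoid space over a field of residue characteristic $p>0$. Let $M$ be a finite $\piet(U)$-module and $\cM$ the corresponding local system. Then $H^i(\piet(U),M)\simeq H^i(U,\cM)$ for all $i$.
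\end{theorem}

This does not globalize with $\piet$, as $\PP^1$ shows.

\item \emph{Constructions of coverings.} Using Lubin--Tate local systems, Howe \cite{Howe1,Howe2} proved that $\pidj$ of a non-trivial abelian variety is non-abelian. He also proved that $\pidj(X)$ depends on the algebraically closed base field when $X$ has a non-constant map to a projective space. On an annulus, coverings have been built by gluing \cite{ALY,Gaulhiac}. For finite covers of hyperbolic curves with a prescribed sheet, see \cite{OpenAI}.
\end{enumerate}

To globalize Thm.\ \ref{thm:achinger} with $\pidj$, we need enough coverings to kill every cohomology class, on $X$ and on all its coverings. There are three obstacles.
\begin{itemize}
\item A proper rigid space may have no non-constant meromorphic functions, so period maps cannot always be pulled back to it.
\item The cohomology of an affinoid is killed by finite \'etale covers, but the covers of different charts are unrelated. In dimension at least two, gluing them involves cocycle conditions on triple overlaps.
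\item Coverings are not stable under composition, so an infinite construction has to be uniform over a fixed open cover of $X$.
\end{itemize}

\subsection*{Our results}
In the next three theorems, $K$ has residue characteristic $p>0$, and $X$ is connected, paracompact and without boundary (in rigid language, partially proper). For instance, $X$ can be any connected proper rigid space, or the analytification of any connected separated $K$-scheme of finite type.

\begin{theorem*}[Asphericity, Thm.\ \ref{thm:aspherical}]
For every finite $\pidj(X)$-module $M$, with associated local system $\cM$, the natural maps
\[
H^i(\pidj(X),M)\longrightarrow H^i(X,\cM),\qquad i\geq 0,
\]
are isomorphisms.
\end{theorem*}

The order of $M$ may be divisible by $p$, and $K$ may have characteristic $0$ or $p$. The coverings needed for the proof come from the following result.

\begin{theorem*}[Extension theorem, Thm.\ \ref{thm:extension}]
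Let $V$ be an affinoid space, \'etale over $X$ in the rigid sense. Then every compact subset of the interior of $V$ has a neighbourhood that embeds, over $X$, as an open subspace of a covering of $X$.
\end{theorem*}

The full statement also extends sections of suitable sheaves from $V$ to the covering. We apply it to two sheaves. The sheaf of trivializations of a cocycle gives asphericity, and the sheaf of lifts to a covering of a subspace gives the next theorem.

\begin{theorem*}[Embedding theorem, Thm.\ \ref{thm:embedding}]
Let $Z$ be a closed analytic subspace of $X$, an affinoid domain in $X$, or a fibre of a morphism with source $X$. If $Z$ is connected, then $\pidj(Z)\to\pidj(X)$ is a topological embedding with closed image.
\end{theorem*}

Thus $\pidj(\PP^n)$ contains the fundamental group of every connected subvariety of $\PP^n$. Finally, we settle the analogues of the results of \cite{Lara}.

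\begin{theorem*}[Fundamental exact sequence, Thm.\ \ref{thm:fes}]
Let $X$ be a geometrically connected space over a non-archimedean field $K$ of any residue characteristic, and let $C$ be a completed algebraic closure of $K$. Then
\[
1\to\pidj(X_C)\to\pidj(X)\to\Gal_K\to 1
\]
is exact, the first map is a topological embedding, and the second is open.
\end{theorem*}

Under the hypotheses of the asphericity theorem, this group extension therefore determines the Galois modules $H^i(X_C,\ZZ/m)$ (Cor.\ \ref{cor:galois}). The homotopy sequence of a morphism turns out to be exact on the left (Cor.\ \ref{cor:fibres}). It is not exact in the middle, and the K\"unneth formula fails, already for $\PP^1\times\PP^1$ (Cor.\ \ref{cor:kunneth}).

To prove the extension theorem, we regard $V$ as an unfinished covering and complete it over one chart of $X$ at a time, returning to each chart infinitely often. Over a single chart, $V$ embeds into a finite \'etale cover (Lm.\ \ref{lem:runge}). This uses Abhyankar's device of adding a large $p$-power to an \'etale map, in the form developed by Kedlaya \cite{Kedlaya} and Achinger \cite{Achinger}. \textbf{The main point is to attach this cover so that the result is again affinoid} (Prop.\ \ref{prop:completion}), since otherwise the process cannot be continued. This step and the induction are modelled on Grauert's method of bumps and on the gluing along Cartan pairs in Oka theory, see \cite{Gromov} and \cite[Ch.\ 5]{Forstneric}.

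\subsection{Conventions and notations}
\begin{itemize}
\item $K$ is complete for a non-trivial non-archimedean absolute value, with valuation ring $K^\circ$ and residue field $\widetilde K$. We fix $\varpi\in K$ with $0<|\varpi|<1$. Except in Section \ref{sec:prelim} and Thm.\ \ref{thm:fes}, we assume $\mathrm{char}\,\widetilde K=p>0$.
\item Affinoid means strictly affinoid. A \emph{space} is a Hausdorff Berkovich analytic space in which every point has an affinoid neighbourhood. Spaces are separated, so a fibre product of affinoids over a space is affinoid. We write $V_U$ for the part of $V$ lying over $U$.
\item Maps that are \'etale in the rigid or adic sense are called \emph{quasi-\'etale}. Sheaves and cohomology are taken on the quasi-\'etale site. For the coefficients we use, this gives the usual \'etale cohomology \cite[\S 3]{Ber94}.
\item $\DD^n$ is the closed unit polydisc. For a tuple of functions $a=(a_i)$ we put $|a|=\max_i|a_i|$ and $a^m=(a_i^m)$.
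\item $G$-sets and $G$-modules are discrete, with continuous action. The $H^i(G,-)$ are the derived functors of invariants on such modules, i.e.\ the cohomology of the topos of $G$-sets. Base points are usually omitted.
\end{itemize}

\section{Coverings, Noohi groups and relative interiors}\label{sec:prelim}

\subsection{Overview of the results in \cite{deJong}}

\begin{defn}
A morphism $Y\to X$ is \emph{ind-finite} over $U\subset X$ if $Y_U$ is a disjoint union of finite \'etale $U$-spaces. It is a \emph{covering} if it is ind-finite over a neighbourhood of each point of $X$.
\end{defn}

The group $\pidj(X)$ is the automorphism group of the fibre functor on coverings at a geometric point. Stabilizers of points of fibres form a basis of neighbourhoods of $1$.

\begin{fact}[{\cite[Thms.\ 2.9, 2.10]{deJong}, \cite[Rmk.\ 7.4.11]{BS}}]\label{fact:dJ}
Let $X$ be connected. The fibre functors at any two geometric points are isomorphic. Each is an equivalence from disjoint unions of coverings to $\pidj(X)$-sets, under which connected coverings correspond to transitive sets. The group $\pidj(X)$ is Noohi. In particular, it is Hausdorff and Ra{\u\i}kov complete.
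\end{fact}

We use one entry of the dictionary in \cite[\S 2.3]{Lara}.

\begin{lemma}\label{lem:criterion}
Let $Z\to X$ be a morphism of connected spaces, where $Z$ may be defined over an extension of $K$. Assume that for every connected covering $Z'\to Z$ there are a covering $Y\to X$ and a $Z$-morphism to $Z'$ from a non-empty clopen part of $Y\times_XZ$. Then $\pidj(Z)\to\pidj(X)$ is a topological embedding with closed image.
\end{lemma}

\begin{proof}
Let $O<\pidj(Z)$ be an open subgroup, and let $Z'$ correspond to $\pidj(Z)/O$. The given morphism is surjective on fibres, so some point $y$ in the fibre of $Y$ maps to the trivial coset. The preimage in $\pidj(Z)$ of the stabilizer of $y$ lies in $O$. Hence the topology of $\pidj(Z)$ is induced from $\pidj(X)$. The map is injective because $\pidj(Z)$ is Hausdorff, and its image is closed because $\pidj(Z)$ is complete.
\end{proof}

\subsection{A reminder on relative interiors}
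We write $\Int(Y/X)$ for the relative interior of a morphism, and $\Int(Y)$ for the interior over the base field. A morphism has \emph{no boundary} if $\Int(Y/X)=Y$.

\begin{fact}[{\cite[\S 2.5, \S 3.3]{Ber90}, \cite[\S 1.5]{Ber93}}]\label{fact:int}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item $\Int(Y/X)$ is open, and its points remain interior after base change. For $g\colon Z\to Y$ one has $\Int(Z/X)=\Int(Z/Y)\cap g^{-1}\Int(Y/X)$. If $Y\subset X$ is an analytic domain, then $\Int(Y/X)$ is its topological interior.
\item Let $V$ be affinoid and $h\colon V\to\DD^n$ a morphism. A point $v$ lies in $\Int(V/\DD^n)$ if and only if the image of $\cO(V)^\circ$ in the residue field of $\cH(v)$ is integral over $\widetilde K[\tilde h_1(v),\dots,\tilde h_n(v)]$. In particular, $\Int(V/\DD^n)$ does not change when $h$ is replaced by $h'$ with $|h-h'|<1$.
\item A morphism of affinoids is finite if and only if it has no boundary. A morphism from a compact space that has no boundary and has finite fibres is finite.
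\end{enumerate}
\end{fact}

We note two consequences. If $t\colon V\to\DD^n$ is finite, then $\{|t|<1\}\subset\Int(V)$. If $X$ has no boundary and $U\subset X$ is an affinoid domain, then $\Int(U)$ is the topological interior of $U$ in $X$.

\begin{lemma}\label{lem:coordinates}
Let $V$ be affinoid of dimension $d$, and let $\Sigma\subset\Int(V)$ be compact. There are a finite morphism $h\colon V\to\DD^d$ and a closed immersion $t\colon V\to\DD^n$ such that $|h|<|\varpi|$ and $|t|<|\varpi|$ on $\Sigma$.
\end{lemma}

\begin{proof}
Choose a Noether normalization $g\colon V\to\DD^d$. At each point of $\Sigma$, the residue of $g_i$ is algebraic over $\widetilde K$. By compactness, there is a non-constant monic $P_i\in K^\circ[T]$ with $|P_i(g_i)|<1$ on $\Sigma$. Take $h_i=P_i(g_i)^m$ with $m\gg0$. To obtain $t$, add to $h$ small non-zero multiples of a set of generators of the $\cO(\DD^d)$-module $\cO(V)$.
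\end{proof}

\begin{lemma}\label{lem:separation}
Let $F_1,F_2$ be disjoint closed subsets of an affinoid $V$. There are tuples $a,b$ in $\cO(V)$, neither having a common zero, such that $|b|\leq|a|$ on $F_1$ and $|a|\leq|\varpi||b|$ on $F_2$.
\end{lemma}

\begin{proof}
This is the density of model functions, cf.\ \cite[\S 7]{Gubler}. The functions $\frac1m\log(|a|/|b|)$ form a $\QQ$-vector space. It is stable under $\max$, contains a non-zero constant, and separates points. By the Stone--Weierstrass theorem it is dense in the continuous functions on $V$. So it contains a function that is positive on $F_1$ and less than $\log|\varpi|$ on $F_2$.
\end{proof}

\section{Extension theorem for coverings and its applications}

\subsection{Completion over an affinoid base}

\begin{lemma}\label{lem:runge}
Let $S\to U$ be a quasi-\'etale morphism of affinoids. Let $c_1,\dots,c_m\in\cO(S)$ satisfy $|c_j|<1$ on $S$. Fix a Banach norm on $\cO(S)$ and $\varepsilon>0$. Then there exist
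\begin{enumerate}[label=(\arabic*)]
\item a finite \'etale morphism $W\to U$ and a $U$-morphism identifying $S$ with a Weierstrass domain of $W$,
\item functions $\tilde c_j\in\cO(W)$ with $|\tilde c_j|\leq1$ on all of $W$ and $\|\tilde c_j|_S-c_j\|<\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $S\neq\emptyset$ and $\varepsilon<1$. By \cite[1.7.1, 1.7.2]{Huber},
\[
\cO(S)=\cO(U)\langle T_1,\dots,T_n\rangle/(g_1,\dots,g_n),
\]
where $J=\det(\partial g_i/\partial T_j)$ is invertible on $S$. Moreover, a small change of the $g_i$ preserves this invertibility and the isomorphism class of $S$ over $U$.

Choose a closed immersion $U\subset\DD^d$, and lift the $g_i$ and $c_j$ to $\DD^{d+n}$. For suitable $\eta>0$ and $\theta<1$, the affinoid
\[
\{g=0,\ |J|\geq\eta,\ |c|\leq\theta\}\subset\DD^{d+n}
\]
is quasi-\'etale over $\DD^d$, and its base change to $U$ is $S$. The assertion is stable under this base change. We may therefore assume that $U=\DD^d$, with coordinates $x$, and then that the $g_i$ are polynomials in $x$ and $T$.

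Choose polynomials $\tilde c_j$ with $\|\tilde c_j|_S-c_j\|<\varepsilon$. For $\rho>1$ in $\sqrt{|K^\times|}$, put
\[
S_\rho=\{g=0,\ |x|\leq\rho,\ |T|\leq\rho\}.
\]
Take $\rho$ so close to $1$ that $J$ is invertible and $|\tilde c_j|<1$ on $S_\rho$. Then $S_\rho$ is quasi-\'etale over $\mathbb{A}^d$, and $S\subset\Int(S_\rho)$. By Lm.\ \ref{lem:coordinates}, there is a finite $h\colon S_\rho\to\DD^d$ with $|h|<1$ on $S$. Fix $\lambda\in K$ with $|\lambda|>\rho$. For $q$ a power of $p$, set
\[
x^{(q)}=x+\lambda h^q .
\]
Since $|\lambda^{-1}x^{(q)}-h^q|<1$, Fact \ref{fact:int}(b),(c) shows that $x^{(q)}$ is a finite map from $S_\rho$ to the polydisc of radius $|\lambda|$. We have
\[
dx^{(q)}_i=dx_i+q\lambda h_i^{q-1}dh_i ,
\]
where $|h_i|\leq1$ and $q\to0$ in $K$. For large $q$ these forms are thus a basis of $\Omega_{S_\rho}$, and $x^{(q)}$ is finite \'etale. Put $W=\{|x^{(q)}|\leq1\}\subset S_\rho$. It is finite \'etale over $\DD^d$ via $x^{(q)}$.

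In $\cO(S)$ we have $x^{(q)}\to x$. So for large $q$, the space $S$ is a Weierstrass domain of $W$. It remains to make the inclusion a morphism over $\DD^d$. As $J$ is invertible, Newton's method gives, for large $q$, tuples $T^{(q)}\in\cO(S)^n$ with $g(x^{(q)},T^{(q)})=0$ and $T^{(q)}\to T$. They define endomorphisms $\beta_q$ of $S$ with $x\circ\beta_q=x^{(q)}$. The operators $\beta_q^*$ tend to the identity in norm, so $\beta_q$ is eventually an automorphism. The composite of $\beta_q^{-1}$ with $S\subset W$ is then a morphism over $\DD^d$. It pulls $\tilde c_j$ back to $(\beta_q^*)^{-1}(\tilde c_j|_S)$, which tends to $\tilde c_j|_S$. A large $q$ satisfies all requirements.
\end{proof}

\begin{corollary}\label{cor:profinite}
For a quasi-\'etale morphism $S\to U$ of connected affinoids, $\piet(S)\to\piet(U)$ is injective.
\end{corollary}

\begin{proof}
Let $S'\to S$ be finite \'etale, and apply Lm.\ \ref{lem:runge} to $S'\to U$. The resulting map $S'\to W\times_US$ is a monomorphism. So every finite $\piet(S)$-set embeds into a finite $\piet(U)$-set.
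\end{proof}

\subsection{Completion over one chart}

\begin{proposition}\label{prop:completion}
Let $X$ be a space without boundary. Let $V$ be an affinoid quasi-\'etale over $X$, and $\Sigma\subset\Int(V)$ a compact set. Let $U\subset X$ be an affinoid domain, and $D\subset\Int(U)$ a compact set. Then there is an affinoid domain $B\subset\Int(V)$ with $\Sigma\subset\Int(B)$ and with the following property.

For every finite \'etale $W_0\to U$ and every $U$-morphism $\sigma\colon B_U\to W_0$, there is an \textbf{affinoid} $V^*$, quasi-\'etale over $X$ and containing $B$ as an affinoid domain, such that
\begin{enumerate}[label=(\arabic*)]
\item $V^*=B\cup V^*_U$;
\item $\sigma$ extends to a $U$-morphism $V^*_U\to W_0$;
\item $V^*\to X$ is finite \'etale over a neighbourhood of $D$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lm.\ \ref{lem:coordinates}, choose a closed immersion $x\colon U\to\DD^d$ with $|x|<|\varpi|$ on $D$. Fix a real number $r$ with $|\varpi|<r<1$, and put
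\[
u=x/\varpi,\qquad U'=\{|u|\leq1\},\qquad Q=\{|x|=1\}.
\]
The subsets $\{|x|<r\}$ and $U\setminus Q$ of $U$ are open in $X$, and $U'$ is a neighbourhood of $D$ in $X$.

\medskip\noindent\textbf{\emph{Step I: Making a bump over $U$.}}
We construct Weierstrass domains $B\subset V'$ of $V$, contained in $\Int(V)$, such that
\begin{equation}\label{eq:bump}
\Sigma\subset\Int(B),\qquad B_{U'}\subset\Int(V'),\qquad V'\setminus B\text{ lies over }\{|x|<r\}.
\end{equation}
Choose a closed immersion $t$ of $V$ into a unit polydisc with $|t|<1$ on $\Sigma$. Let $a,b$ be given by Lm.\ \ref{lem:separation} for $F_1=V_{U'}$ and $F_2=V\setminus V_{\{|x|<r\}}$. Pick $\lambda\in K^\times$ with $|\lambda|<\max(|a|,|b|)$ everywhere on $V$. For $k\gg0$, the function $\phi=|t|^k\max(|a|,|b|)$ is less than $|\varpi\lambda|$ on $\Sigma$. Put
\[
V'=\{\phi\leq|\lambda|\},\qquad B=V'\cap\{|t|^k|a|\leq|\varpi\lambda|\}.
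\]
On $V'$ we have $|t|<1$, so $V'\subset\Int(V)$. The open set $\{\phi<|\varpi\lambda|\}$ contains $\Sigma$ and lies in $B$. On $B\cap F_1$ we have $\phi=|t|^k|a|<|\lambda|$. On $V'\cap F_2$ we have $|t|^k|a|\leq|\varpi|\phi\leq|\varpi\lambda|$. These three statements give \eqref{eq:bump}.

Write $A=V'_U$ and $S=B_U$. Then $V'=A\cup B$ and $A\cap B=S$. If $S$ is empty, we take $V^*=B$. From now on $S\neq\emptyset$, and $W_0$ and $\sigma$ are given.

\medskip\noindent\textbf{\emph{Step II: Choosing coordinates and constants.}}
We claim that there is a closed immersion $y\colon V'\to\DD^n$ whose coordinates can be written as finite sums
\begin{equation}\label{eq:expansion}
y_j|_S=\sum_I c_{jI}u^I,\qquad c_{jI}\in\cO(S),\quad |c_{jI}|<1\text{ on }S .
\end{equation}
By \eqref{eq:bump} and Lm.\ \ref{lem:coordinates}, there is a closed immersion $z$ of $V'$ into a unit polydisc with $|z|<1$ on $B_{U'}$. The powers $z_j^m$ tend to zero in $\cO(B_{U'})=\cO(S)\langle\zeta\rangle/(\zeta-u)$. So for $m\gg0$ there are $R_{ij}\in\cO(S)\langle\zeta\rangle$ such that
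\[
P_j=z_j^m-\sum_i(\zeta_i-u_i)R_{ij}
\]
has Gauss norm less than $1$. After truncating, we may assume that the $R_{ij}$ are polynomials. Then $P_j$ is a polynomial with $P_j(u)=z_j^m$ on $S$. The tuple $y=(z^m,\varpi z)$ is again a closed immersion, and it satisfies \eqref{eq:expansion}.

Fix Banach algebra norms on $\cO(B)$ and $\cO(S)$, the latter with $\|x_i\|\leq1$ and $\|y_j\|\leq1$. Give $\cO(\DD^{d+n})$ the Gauss norm. The map $(x,y)\colon A\to\DD^{d+n}$ is a closed immersion. By Tate's acyclicity theorem for $V'=A\cup B$, the map
\[
\delta\colon\cO(\DD^{d+n})\oplus\cO(B)\to\cO(S),\qquad(F,g)\mapsto F(x,y)|_S-g|_S,
\]
is therefore surjective. By the open mapping theorem, there is $\kappa\geq1$ such that each $h\in\cO(S)$ has a preimage of norm at most $\kappa\|h\|$.

The $dy_j$ generate the finite $\cO(B)$-module $\Omega_B$, and this is an open condition on $y|_B$. Fix $\varepsilon>0$ with $\kappa\varepsilon<1$, so small that the differentials of any tuple within distance $\kappa\varepsilon$ of $y|_B$ generate $\Omega_B$.

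\medskip\noindent\textbf{\emph{Step III: Constructing the piece to be attached.}}
Apply Lm.\ \ref{lem:runge} to $\sigma\colon S\to W_0$ and the functions $c_{jI}$. We get a finite \'etale $\overline W\to W_0$ containing $S$ as a Weierstrass domain, and functions $\tilde c_{jI}$ bounded by $1$ on $\overline W$. Put $\tilde y_j=\sum_I\tilde c_{jI}u^I$. If the approximation is close enough, then
\[
\|\tilde y_j|_S-y_j|_S\|\leq\varepsilon,\qquad\text{and}\qquad|\tilde y|\leq1\text{ on }\overline W_{U'} .
\]
So $W_1=\{|\tilde y|\leq1\}\subset\overline W$ contains both $S$ and $\overline W_{U'}$.

We claim that \emph{$S$ is a neighbourhood in $W_1$ of each point $s\in S$ lying over $Q$}. By \eqref{eq:bump}, $s\in\Int(S/A)$. Hence $s$ is an interior point of $(x,y)\colon S\to\DD^{d+n}$. By Fact \ref{fact:int}(b), it is also an interior point of $(x,\tilde y)\colon S\to\DD^{d+n}$. This last map factors through $W_1$. Thus $s\in\Int(S/W_1)$, which is the claim.

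It follows that the set $E$ of points of $W_1\setminus S$ lying over $Q$ is compact. We now cut it away. Write $S=\{|e|\leq1\}$ for a tuple $e$ in $\cO(\overline W)$, and let $v$ be the tuple of all functions
\[
\gamma\, e_j^{\,l}\,x_i^{\,l'},
\]
with $\gamma\in K^\times$ and integers $l,l'$ chosen in the following order.
\begin{itemize}
\item The $e_j$ and $x_i$ are power-bounded on $S$. Choose $\gamma$ so that all these functions have norm at most $\varepsilon$ in $\cO(S)$, for all $l$ and $l'$.
\item On the compact set $E$ we have $|e|>1$ and $|x|=1$. Choose $l$ so that $|v|>1$ on $E$, for all $l'$.
\item Over $U'$ we have $|x|\leq|\varpi|$. Choose $l'$ so that $|v|\leq1$ on $\overline W_{U'}$.
\end{itemize}
Put
\[
W=\{|\tilde y|\leq1,\ |v|\leq1\}\subset\overline W .
\]
This affinoid contains $S$ and $\overline W_{U'}$. The closure of $W\setminus S$ has no point over $Q$.

Let $V^*$ be obtained by gluing $W$ and $B$ along $S$ \cite[Prop.\ 1.3.3]{Ber93}. It is compact, Hausdorff and quasi-\'etale over $X$, and $V^*_U=W$. A point of $V^*$ lying over $U\setminus Q$ has $W$ as a neighbourhood, and every other point has $B$ as a neighbourhood. Properties (1) and (2) are clear. Property (3) holds because $V^*_{U'}=\overline W_{U'}$. It remains to prove that $V^*$ is affinoid.

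\medskip\noindent\textbf{\emph{Step IV: Producing global functions.}}
Every $F\in\cO(\DD^{d+n})$ defines a function $F(x,\tilde y)$ on $W$, bounded by $\|F\|$. Define
\[
\tilde\delta(F,g)=F(x,\tilde y)|_S-g|_S .
\]
Then $\|\tilde\delta-\delta\|\leq\varepsilon<\kappa^{-1}$. By successive approximation, $\tilde\delta$ is surjective with the same constant $\kappa$.

Suppose that $w\in\cO(W)$ and $g\in\cO(B)$ satisfy $\|w|_S-g|_S\|\leq\varepsilon$. Write $w|_S-g|_S=\tilde\delta(F,g')$ with $\|F\|,\|g'\|\leq\kappa\varepsilon$. Then $w-F(x,\tilde y)$ and $g-g'$ agree on $S$, so they define a function on $V^*$.

Apply this to each coordinate of the pair of tuples $(\tilde y,v)$ on $W$ and $(y,0)$ on $B$. We obtain a morphism $\psi\colon V^*\to\DD^N$ with
\begin{equation}\label{eq:psi}
|\psi-(\tilde y,v)|<1\text{ on }W,\qquad\|\psi|_B-(y,0)|_B\|\leq\kappa\varepsilon<1 .
\end{equation}

\medskip\noindent\textbf{\emph{Step V: Checking that $\psi$ is finite.}}
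We first show that $\psi$ has no boundary. Let $w$ be a point of $V^*$.

Suppose that $w$ lies over $U\setminus Q$. Then $w\in\Int(\overline W)$, as $\overline W$ is finite over $U$. So $w$ is an interior point of $(\tilde y,v)\colon\overline W\to\mathbb{A}^N$, and hence of its base change $(\tilde y,v)\colon W\to\DD^N$. By \eqref{eq:psi} and Fact \ref{fact:int}(b), it is an interior point of $\psi|_W$. As $W$ is a neighbourhood of $w$, it is an interior point of $\psi$.

Otherwise, $B$ is a neighbourhood of $w$ in $V^*$, and also in $V'$ by \eqref{eq:bump}. The map $(y,0)\colon V'\to\DD^N$ is a closed immersion, so $w$ is an interior point of $(y,0)|_B$. We conclude again by \eqref{eq:psi} and Fact \ref{fact:int}(b).

Now let $\Phi$ be a fibre of $\psi$. It is compact and has no boundary over its base field. By the choice of $\varepsilon$, the affinoid $\Phi\cap B$ has no non-zero differentials, so it is finite over that field. In particular it has no boundary, and is therefore clopen in $\Phi$. Its complement is clopen both in $\Phi$ and in the affinoid $\Phi\cap W$. It is thus an affinoid without boundary, hence finite.

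By Fact \ref{fact:int}(c), $\psi$ is finite, and so $V^*$ is affinoid.
\end{proof}

\subsection{The extension theorem}

\begin{defn}
Let $\cF$ be a sheaf of sets on a space $X$ without boundary. An affinoid domain $U\subset X$ is \emph{$\cF$-small} if it satisfies the following condition. Let $V$ be an affinoid quasi-\'etale over $X$, let $s\in\cF(V)$, and let $S\subset\Int(V)$ be an affinoid domain lying over $U$. Then there are a finite \'etale $W\to U$, a $U$-morphism $S\to W$, and an element of $\cF(W)$ that pulls back to $s|_S$.

We call $\cF$ \emph{locally extendable} if every point of $X$ has an $\cF$-small affinoid neighbourhood.
\end{defn}

The final sheaf is locally extendable, since one can take $W=U$. For this sheaf, the next theorem is the statement in the introduction.

\begin{theorem}\label{thm:extension}
Let $X$ be a connected paracompact space without boundary, and $\cF$ a locally extendable sheaf on $X$. Let $V$ be an affinoid quasi-\'etale over $X$, let $s\in\cF(V)$, and let $\Sigma\subset\Int(V)$ be compact. Then there are a covering $Y\to X$, an open neighbourhood $Y_0$ of $\Sigma$ in $V$, an open immersion $Y_0\to Y$ over $X$, and an element of $\cF(Y)$ extending $s|_{Y_0}$.
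\end{theorem}

\begin{proof}
Being connected, paracompact and locally compact, $X$ is $\sigma$-compact. So we can choose a sequence of pairs $(U_n,D_n)_{n\geq0}$, with $U_n$ an $\cF$-small affinoid domain and $D_n\subset\Int(U_n)$ compact, such that the topological interiors of the $D_n$ cover $X$. We arrange that \emph{each pair occurs infinitely often}.

We construct affinoids $V_n$ quasi-\'etale over $X$, sections $s_n\in\cF(V_n)$, and compact sets $\Sigma_n\subset\Int(V_n)$. Start with $V_0=V$, $s_0=s$, and a compact neighbourhood $\Sigma_0$ of $\Sigma$ in $\Int(V)$.

Given the data at stage $n$, let $B_n$ be provided by Prop.\ \ref{prop:completion} for $(V_n,\Sigma_n,U_n,D_n)$. Since $U_n$ is $\cF$-small, the restriction of $s_n$ to $(B_n)_{U_n}$ is pulled back from a section over a finite \'etale $U_n$-space $W_0$. Let $V_{n+1}$ be the corresponding affinoid $V^*$. By (1) and (2) of the proposition, $s_n|_{B_n}$ and the pullback of the section over $W_0$ glue to $s_{n+1}\in\cF(V_{n+1})$. The compact set $(V_{n+1})_{D_n}$ lies in $\Int(V_{n+1})$, by (3) and because $X$ has no boundary. So does $\Sigma_n\subset\Int(B_n)$. Let $\Sigma_{n+1}\subset\Int(V_{n+1})$ be a compact neighbourhood of $\Sigma_n\cup(V_{n+1})_{D_n}$.

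Let $Y_n$ be the topological interior of $\Sigma_n$ in $V_n$. The set $\Int(B_n)$ is open in both $V_n$ and $V_{n+1}$. We thus have open immersions $Y_n\subset Y_{n+1}$ over $X$, compatible with the sections $s_n$. Their union $Y$ is a Hausdorff space over $X$, and the $s_n$ glue to an element of $\cF(Y)$.

It remains to see that $Y$ is a covering. Let $O$ be the topological interior of some $D_m$. For each of the infinitely many $n$ with $D_n=D_m$, we have $(Y_{n+1})_O=(V_{n+1})_O$, and this is finite \'etale over $O$. So $Y_O$ is an increasing union of open subspaces that are finite \'etale over $O$. Each is clopen in the next. The successive differences show that $Y$ is ind-finite over $O$.
\end{proof}

\subsection{Fundamental groups of subspaces}

\begin{theorem}\label{thm:embedding}
Let $X$ be a connected paracompact space without boundary. Let $Z$ be one of the following:
\begin{enumerate}[label=(\alph*)]
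\item a closed analytic subspace of $X$;
\item an affinoid domain in $X$;
\item the fibre $X_t$ of a morphism of spaces $X\to P$ over a point $t\in P$.
\end{enumerate}
If $Z$ is connected, then $\pidj(Z)\to\pidj(X)$ is a topological embedding with closed image.
\end{theorem}

In each case, $Z\to X$ is a homeomorphism onto a closed subset and preserves completed residue fields. We need two further properties.

\begin{lemma}\label{lem:spreading}
Let $Z$ be as above, and let $U$ be a sufficiently small affinoid neighbourhood of a point of $X$.
\begin{enumerate}[label=(\arabic*)]
\item The affinoid neighbourhoods $T$ of $Z\cap U$ in $U$ form a basis of neighbourhoods.
\item Every finite \'etale $Z_0\to Z\cap U$ extends to a finite \'etale $T_0\to T$, for some such $T$. If $V$ is an affinoid quasi-\'etale over $X$, then every morphism $V_{Z\cap U}\to Z_0$ over $Z$ extends to a $T$-morphism $V_T\to T_0$, after shrinking $T$.
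\end{enumerate}
\end{lemma}

\begin{proof}
(1) By compactness, it is enough to write $Z\cap U$ as an intersection of affinoid neighbourhoods. In case (a), use the domains $\{|g|\leq\eta\}$, where $g$ generates the ideal of $Z\cap U$. In case (c), use the preimages of the affinoid neighbourhoods of $t$.

In case (b), we show that $Z$ is a Weierstrass domain near each $z\in Z$, after which it suffices to enlarge the radii. Let $h\colon Z\to\DD^n$ be a closed immersion. As $\cO_{X,z}$ has dense image in $\cH(z)$, for small $U$ there is a tuple $h'$ in $\cO(U)$ with $|h-h'|<1$ on $Z\cap U$. By Fact \ref{fact:int}(b), $z$ is an interior point of $h'\colon Z\cap U\to\DD^n$. This map factors through $U\cap\{|h'|\leq1\}$, so the two domains agree near $z$.

(2) Finite \'etale covers of open subsets form a stack on the topological space of an analytic space. Its stalk at $z$ is the category of finite \'etale covers of $\cH(z)$, by \cite[Thm.\ 3.4.1]{Ber93}. So the stack of $U$ restricts to the stack of $Z\cap U$. On a compact Hausdorff space, objects and morphisms of a stack over a closed subset extend to a neighbourhood. Apply this to $Z\cap U\subset U$ and to $V_{Z\cap U}\subset V_U$, and use (1).
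\end{proof}

\begin{proof}[Proof of Thm.\ \ref{thm:embedding}]
Let $Z'\to Z$ be a connected covering. Define a sheaf on $X$ by
\[
\cF(V)=\Hom_Z(V_Z,\ Z'\sqcup Z).
\]
A section is a clopen part of $V_Z$ together with a lift of that part to $Z'$.

We check that $\cF$ is locally extendable. Around a given point of $X$, choose an affinoid neighbourhood $U^+$ as in Lm.\ \ref{lem:spreading}, with $Z'$ ind-finite over $Z\cap U^+$. Let $U\subset\Int(U^+)$ be a smaller affinoid neighbourhood. We show that $U$ is $\cF$-small.

Let $V$, $s$ and $S$ be as in the definition. By compactness, $s$ maps $V_{Z\cap U^+}$ into a clopen part $Z_0$ of $(Z'\sqcup Z)_{Z\cap U^+}$ that is finite \'etale over $Z\cap U^+$. By Lm.\ \ref{lem:spreading}, this map extends to $\sigma\colon V_T\to T_0$, where $T$ is an affinoid neighbourhood of $Z\cap U^+$ in $U^+$ and $T_0\to T$ is finite \'etale. Note that $Z\cap U\subset\Int(T)$.

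Apply Prop.\ \ref{prop:completion} with $(S,T,Z\cap U,T_0)$ in the roles of $(\Sigma,U,D,W_0)$. We get an affinoid $V^*\supset S$ such that $V^*_{Z\cap U}$ is finite \'etale over $Z\cap U$. We also get a morphism $V^*_{Z\cap U}\to Z_0$ extending $s|_S$.

By Lm.\ \ref{lem:runge}, $V^*_U$ is an affinoid domain in a finite \'etale $U$-space $W$. The inclusion $V^*_{Z\cap U}\subset W_Z$ is a monomorphism between finite \'etale spaces over $Z\cap U$, so it is clopen. We extend our morphism to $W_Z$ by sending the complement to the summand $Z$. This is an element of $\cF(W)$ extending $s|_S$, as required.

Next, we need an initial section. Take $U^+$ as above around a point $z\in Z$. Choose a clopen part $Z_0$ of $Z'_{Z\cap U^+}$ that is finite \'etale over $Z\cap U^+$ and has a point $z'$ over $z$. Extend it to $T_0\to T$. Then $V=T_0$ is affinoid, $z'\in\Int(V)$, and $V_Z=Z_0\to Z'$ is a section of $\cF$.

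Apply Thm.\ \ref{thm:extension} with $\Sigma=\{z'\}$. It gives a covering $Y\to X$ and a morphism $Y_Z\to Z'\sqcup Z$ for which the preimage of $Z'$ is non-empty. We conclude by Lm.\ \ref{lem:criterion}.
\end{proof}

\section{Fundamental exact sequence}

\subsection{Statement and proof}
In this subsection the residue characteristic is arbitrary, and $X$ may have boundary. For schemes, \cite{Lara} constructs Galois invariant open subgroups from a van Kampen presentation. We take instead the direct image of a covering along the infinite extension $C/K$.

\begin{theorem}\label{thm:fes}
Let $C$ be a completed algebraic closure of $K$, and let $X$ be a space with $X_C$ connected. Then
\[
1\to\pidj(X_C)\to\pidj(X)\to\Gal_K\to1
\]
is an exact sequence of abstract groups. The first map is a topological embedding, and the second is open.
\end{theorem}

\begin{proof}
Write $\overline\Pi=\pidj(X_C)$ and $\Pi=\pidj(X)$. Topologically, the projection $q\colon X_C\to X$ is the quotient by $\Gal_K$ \cite[\S 1.3]{Ber90}. So it is open and closed, and its fibres are profinite. The same holds for any space in place of $X$.

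\emph{The first map.} Let $Y\to X_C$ be a connected covering. We show that the sheaf $q_*Y\colon T\mapsto\Hom_{X_C}(T_C,Y)$ is represented by a non-empty covering of $X$.

Let $x\in X$. The fibre $q^{-1}(x)$ is profinite, so it is covered by finitely many \emph{disjoint} open subsets of $X_C$ over which $Y$ is ind-finite. Their union contains $U_C$ for some affinoid neighbourhood $U$ of $x$. Thus $Y_{U_C}$ is a filtered union of clopen parts $Y_\alpha$ that are finite \'etale over $U_C$.

Finite \'etale covers of the base change of an affinoid to $C$, and the morphisms between them, descend to finite separable extensions $L/K$. So for an affinoid $T$ quasi-\'etale over $U$,
\[
(q_*Y)(T)=\varinjlim_{\alpha,L}\Hom_{U_L}(T_L,Y_{\alpha,L})=\varinjlim_{\alpha,L}\Hom_U(T,R_{\alpha,L}).
\]
Here $Y_{\alpha,L}$ is a model of $Y_\alpha$ over $U_L$, and $R_{\alpha,L}$ is its Weil restriction along $U_L\to U$. Each $R_{\alpha,L}$ is finite \'etale over $U$. The transition maps are monomorphisms, hence clopen immersions. So $q_*Y$ is represented over $U$ by a disjoint union of finite \'etale spaces. This union is non-empty, because some $Y_\alpha$ surjects onto $U_C$.

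These local spaces glue to a covering $R\to X$, and there is a tautological map $R_C\to Y$. By Lm.\ \ref{lem:criterion}, $\overline\Pi\to\Pi$ is a topological embedding with closed image.

\emph{Exactness in the middle.} Let $N$ be the kernel of $\Pi\to\Gal_K$. Clearly $\overline\Pi\subset N$. Let $O<\Pi$ be open, with associated connected covering $Y$. Choose $y\in Y$ with $\cH(y)$ finite over $K$.

Every connected component of $Y_C$ surjects onto $Y$, and so meets the fibre over $y$. This fibre is fixed pointwise by $\Gal_L$ for some finite Galois extension $L/K$. Hence $\Gal_L$ preserves each component, and $\pi_0(Y_C)=\pi_0(Y_L)$. In other words, $\overline\Pi$ and the preimage of $\Gal_L$ in $\Pi$ have the same orbits on $\Pi/O$. It follows that $N\subset\overline\Pi\,O$. As $O$ is arbitrary and $\overline\Pi$ is closed, $N=\overline\Pi$.

\emph{The second map.} With $O$ and $y$ as above, a path in $Y$ from $y$ to the base point gives a homomorphism $\Gal_{\cH(y)}\to O$. Its image in $\Gal_K$ is open. So $\Pi\to\Gal_K$ is an open map. Its image is dense because every $X_L$ is connected, and therefore it is surjective.
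\end{proof}

\subsection{Homotopy sequence and K\"unneth formula}
We return to residue characteristic $p>0$.

\begin{corollary}\label{cor:fibres}
Let $X$ be a connected paracompact space without boundary, and $X\to P$ any morphism of spaces. Let $t\in P$, and let $X_{\bar t}$ be the fibre over a completed algebraic closure of $\cH(t)$. If $X_{\bar t}$ is connected, then $\pidj(X_{\bar t})\to\pidj(X)$ is a topological embedding with closed image.

The same holds for $\Gal_{\cH(x)}\to\pidj(X)$, for every $x\in X$.
\end{corollary}

\begin{proof}
For the first claim, combine Thm.\ \ref{thm:fes} for $X_t$ with Thm.\ \ref{thm:embedding}(c). The second is Thm.\ \ref{thm:embedding}(c) for the identity of $X$.
\end{proof}

\begin{corollary}\label{cor:kunneth}
Let $K$ be algebraically closed, and take $(0,0)$ as the base point of $X=\PP^1\times\PP^1$. The image of $\pidj(\PP^1\times\{0\})$ in $\pidj(X)$ is closed but not normal. So the homotopy sequence of the second projection is not exact in the middle, even up to topological closure, and the map
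\[
\pidj(\PP^1\times\PP^1)\to\pidj(\PP^1)\times\pidj(\PP^1)
\]
is not injective.
\end{corollary}

\begin{proof}
Let $\Pi_1$ and $\Pi_2$ be the images of the fundamental groups of the two axes. They are closed by Thm.\ \ref{thm:embedding}. They intersect trivially, since the first projection is injective on $\Pi_1$ and trivial on $\Pi_2$.

Suppose that $\Pi_1$ is normal. By symmetry so is $\Pi_2$, and then the two groups commute. The map $X\to\mathrm{Sym}^2\PP^1=\PP^2$ restricts to the same closed immersion $\PP^1\to\PP^2$ on both axes. So $\pidj(\PP^1)$ has abelian image in $\pidj(\PP^2)$, and is itself abelian by Thm.\ \ref{thm:embedding}. But by Cor.\ \ref{cor:fibres} it contains the Galois group of the Gauss point, which surjects onto the non-abelian group $\Gal_{\widetilde K(T)}$. This is a contradiction.

If the displayed map were injective, $\Pi_1$ would be the kernel of the second projection, and hence normal.
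\end{proof}

\section{Asphericity}

\subsection{Statement of the result and examples}
Let $X$ be connected, and put $\Pi=\pidj(X)$. Send a $\Pi$-set to the sheaf represented by the corresponding disjoint union of coverings. This functor is fully faithful by Fact \ref{fact:dJ}. It preserves finite limits, coproducts and epimorphisms, and hence all colimits. It is thus the inverse image $\rho^*$ of a morphism $\rho$ from the topos of sheaves on $X$ to the topos of $\Pi$-sets.

\begin{theorem}\label{thm:aspherical}
Let $X$ be a connected paracompact space without boundary. Let $M$ be a finite $\Pi$-module or, more generally, a torsion $\Pi$-module such that $\rho^*M$ is a covering. Then
\[
\rho^*\colon H^i(\Pi,M)\longrightarrow H^i(X,\rho^*M)
\]
is an isomorphism for all $i\geq0$.
\end{theorem}

\begin{example}
Over $\mathbb{C}_p$, the space $\PP^n$ has no non-trivial finite \'etale covers. Nevertheless, for every $m\geq1$,
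\[
H^*(\pidj(\PP^n),\ZZ/m)\simeq(\ZZ/m)[h]/(h^{n+1}),\qquad\deg h=2 .
\]
\end{example}

\begin{corollary}\label{cor:galois}
Let $X$ be a geometrically connected paracompact space without boundary. The homomorphism $\pidj(X)\to\Gal_K$ determines the rings $H^*(X_C,\ZZ/m)$ together with their Galois action.
\end{corollary}

\begin{proof}
By Thm.\ \ref{thm:fes}, the kernel is $\overline\Pi=\pidj(X_C)$. By Thm.\ \ref{thm:aspherical}, $H^*(\overline\Pi,\ZZ/m)=H^*(X_C,\ZZ/m)$. An element of $\Gal_K$ acts on $X_C$ over $X$. After a choice of path, it therefore acts on $\overline\Pi\subset\Pi$ through conjugation by a lift to $\Pi$. The isomorphism $\rho^*$ is natural, and inner automorphisms act trivially on cohomology. So the Galois action is the one defined by the group extension.
\end{proof}

\subsection{Preparation for the proof of Theorem \ref{thm:aspherical}}
Thm.\ \ref{thm:achinger} allows us to kill a class on a finite \'etale cover of an affinoid. We need to do this while keeping a trivialization that is already given on a smaller affinoid.

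\begin{lemma}\label{lem:relative}
Let $S\to U$ be a quasi-\'etale morphism of affinoids. Let $\cM$ be a filtered union of finite local systems of abelian groups on $U$. Consider the factorizations $S\to W\to U$ with $W\to U$ finite \'etale.
\begin{enumerate}[label=(\arabic*)]
\item A class in $H^i(U,\cM)$ that vanishes on $S$ vanishes on some such $W$.
\item Every class in $H^i(S,\cM)$ is the pullback of a class on some such $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cohomology of affinoids commutes with filtered colimits, so we may assume that $\cM$ is finite. We can treat the connected components of $S$ separately and take the disjoint union of the resulting spaces $W$. So let $S$ and $U$ be connected, and let $M$ be the stalk of $\cM$.

By Cor.\ \ref{cor:profinite}, $\piet(S)$ is a closed subgroup of the profinite group $\piet(U)$. Therefore
\[
H^i(\piet(S),M)=\varinjlim_O H^i(O,M),
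\]
where $O$ runs over the open subgroups containing $\piet(S)$. Each $O$ is $\piet(W)$ for a factorization as in the statement. By Thm.\ \ref{thm:achinger}, applied to $S$ and to the affinoids $W$, this reads $H^i(S,\cM)=\varinjlim_WH^i(W,\cM)$. Both claims follow.
\end{proof}

\subsection{Proof that cohomology is killed by coverings}

\begin{proposition}\label{prop:kill}
Let $X$ and $M$ be as in Thm.\ \ref{thm:aspherical}, and put $\cM=\rho^*M$. Let $Y\to X$ be a connected covering, and let $\xi\in H^i(Y,\cM)$ with $i\geq1$. Then there are a connected covering $Y'\to X$ and an $X$-morphism $g\colon Y'\to Y$ with $g^*\xi=0$.
\end{proposition}

\begin{proof}
Choose an injective resolution $\cM\to I^\bullet$ on $X$, and put $I^{-1}=0$. Represent $\xi$ by a cocycle $z\in I^i(Y)$. Define a sheaf of sets on $X$ by
\[
\cF(V)=\{(g,\tau)\mid g\in\Hom_X(V,Y),\ \tau\in I^{i-1}(V),\ d\tau=g^*z\}.
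\]

Let $U\subset X$ be an affinoid domain over which both $Y$ and $\cM$ are ind-finite. Every point of $X$ has such a neighbourhood. A torsion module over a profinite group is the union of its finite submodules, so $\cM|_U$ is a filtered union of finite local systems. We claim that $U$ is $\cF$-small.

Let $S$ be an affinoid quasi-\'etale over $U$, and let $(g,\tau)\in\cF(S)$. As $S$ is compact, $g$ factors through a clopen part $W$ of $Y_U$ that is finite \'etale over $U$. We now replace $W$ three times by a finite \'etale $W$-space through which $S\to W$ factors.
\begin{enumerate}
\item The class of $z|_W$ vanishes on $S$. By Lm.\ \ref{lem:relative}(1), we may assume that $z|_W=d\tau'$ with $\tau'\in I^{i-1}(W)$.
\item Now $\tau-\tau'|_S$ is a cocycle. By Lm.\ \ref{lem:relative}(2), we may assume that its class comes from $W$. After adding a cocycle to $\tau'$, we have $\tau-\tau'|_S=d\beta$ with $\beta\in I^{i-2}(S)$.
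\item By Lm.\ \ref{lem:runge}, we may assume that $S\to W$ is a monomorphism. As $I^{i-2}$ is injective, $\beta$ extends to some $\beta'\in I^{i-2}(W)$.
\end{enumerate}
The map $W\to Y$ and the cochain $\tau'+d\beta'$ form an element of $\cF(W)$ that pulls back to $(g,\tau)$. This proves the claim, so $\cF$ is locally extendable.

As $i\geq1$, the cocycle $z$ is locally a coboundary. So $\cF(V)\neq\emptyset$ for some non-empty affinoid $V$ quasi-\'etale over $X$. Apply Thm.\ \ref{thm:extension}, taking for $\Sigma$ a classical point of $V$. We get a non-empty covering of $X$ with a section of $\cF$. Any of its connected components can serve as $Y'$.
\end{proof}

\begin{proof}[End of the proof of Thm.\ \ref{thm:aspherical}]
Since $\rho^*$ is fully faithful, $\rho_*\rho^*M=M$. For $i\geq1$, the sheaf $R^i\rho_*\rho^*M$ is associated with the presheaf $T\mapsto H^i(\rho^*T,\rho^*M)$ on the site of transitive $\Pi$-sets. In this site every morphism is a cover, and the objects correspond to connected coverings of $X$. By Prop.\ \ref{prop:kill}, every section of the presheaf vanishes on a cover. Hence $R^i\rho_*\rho^*M=0$ for $i\geq1$, and the Leray spectral sequence of $\rho$ gives the theorem.
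\end{proof}

\begin{rmk}
The residue characteristic enters the proof only through Lm.\ \ref{lem:runge} and Thm.\ \ref{thm:achinger}. The former is false in residue characteristic zero. Over an algebraically closed field of that kind, the closed disc has trivial $\piet$ while the circle $\{|T|=1\}$ does not, contrary to Cor.\ \ref{cor:profinite}. The assumption that $X$ has no boundary is needed for the bumps in Prop.\ \ref{prop:completion} to keep enlarging $V$. We make no claim of asphericity for spaces with boundary, or for non-torsion coefficients.
\end{rmk}

\begin{thebibliography}{HHL+25}

\bibitem[Ach17]{Achinger} P.~Achinger, \emph{Wild ramification and $K(\pi,1)$ spaces}, Invent. Math. 210 (2017), 453--499.

\bibitem[ALY22]{ALY} P.~Achinger, M.~Lara, A.~Youcis, \emph{Variants of the de Jong fundamental group}, arXiv:2203.11750.

\bibitem[Ber90]{Ber90} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, AMS, 1990.

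\bibitem[Ber93]{Ber93} V.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993), 5--161.

\bibitem[Ber94]{Ber94} V.~Berkovich, \emph{Vanishing cycles for formal schemes}, Invent. Math. 115 (1994), 539--571.

\bibitem[BS15]{BS} B.~Bhatt, P.~Scholze, \emph{The pro-\'etale topology for schemes}, Ast\'erisque 369 (2015), 99--201.

\bibitem[dJ95]{deJong} A.~J.~de Jong, \emph{\'Etale fundamental groups of non-Archimedean analytic spaces}, Compositio Math. 97 (1995), 89--118.

\bibitem[For17]{Forstneric} F.~Forstneri\v{c}, \emph{Stein manifolds and holomorphic mappings}, 2nd ed., Springer, 2017.

\bibitem[Gau22]{Gaulhiac} S.~Gaulhiac, \emph{Comparison between admissible and de Jong coverings of rigid analytic spaces in mixed characteristic}, arXiv:2201.08065.

\bibitem[Gro89]{Gromov} M.~Gromov, \emph{Oka's principle for holomorphic sections of elliptic bundles}, J. Amer. Math. Soc. 2 (1989), 851--897.

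\bibitem[Gub98]{Gubler} W.~Gubler, \emph{Local heights of subvarieties over non-Archimedean fields}, J. Reine Angew. Math. 498 (1998), 61--113.

\bibitem[HHL+25]{HHLMMW} P.~Haine, T.~Holzschuh, M.~Lara, C.~Mair, L.~Martini, S.~Wolf, \emph{The condensed homotopy type of a scheme}, with an appendix by B.~Zavyalov, arXiv:2510.07443.

\bibitem[How25a]{Howe1} S.~Howe, \emph{The de Jong fundamental group of a non-trivial abelian variety is non-abelian}, arXiv:2512.09661.

\bibitem[How25b]{Howe2} S.~Howe, \emph{The de Jong fundamental group of $\PP^1_C$ depends on $C$ and is not always topologically countably generated}, arXiv:2512.09651.

\bibitem[Hub96]{Huber} R.~Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Aspects of Math. E30, Vieweg, 1996.

\bibitem[Ked05]{Kedlaya} K.~Kedlaya, \emph{More \'etale covers of affine spaces in positive characteristic}, J. Algebraic Geom. 14 (2005), 187--192.

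\bibitem[Lar19]{Lara} M.~Lara, \emph{Fundamental exact sequence for the pro-\'etale fundamental group}, arXiv:1910.14015.

\bibitem[Ope26]{OpenAI} OpenAI, \emph{\'Etale covers with a prescribed exterior sheet}, preprint, 2026, github.com/openai/math.

\bibitem[Sch13]{Scholze} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013), e1.

\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\end{thebibliography}

\end{document}
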